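\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand\qed{\hfill$\Box$\par\bigskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bN}{\mathbb N}
\newcommand{\bH}{\mathbb H}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\uJ}{\underline J}
\newcommand{\oJ}{\overline J}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\pf}[1]{\noindent{\bf\em #1.}\ }

\begin{document}

\title{Gelation for the Smoluchowski Equation with Diffusion\\ and Bounded Coagulation Propensities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Smoluchowski coagulation equation with diffusion can lose mass in finite time even when the coagulation propensities $\alpha(n,m)$ are bounded, or tend to zero like any prescribed power. In every dimension and for every $b>0$, we give a non-increasing diffusion rate $d(n)\asymp n^{-b}$ and propensities $\alpha(n,m)\le C(n+m)^{1-b/2}\log^P(n+m)$ for which a smooth, compactly supported mixture of monomers and dimers gels. The solution is unique and each of its densities is smooth. On the line the exponent $1-b/2$ is optimal, since mass is conserved if the logarithm is removed. The proof constructs an infinite sequence of reaction fronts. Each front compresses the flux of mass into a thinner slab and supplies the reactants for the next.
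\end{abstract}

\section{Introduction}

Consider particles of integer mass that diffuse in $\bR^N$ and merge in pairs. In Smoluchowski's description, the density $f_n\ge0$ of particles of mass $n$ evolves according to
\begin{equation}\label{eq}
\partial_tf_n=d(n)\Delta f_n+Q_n^+-Q_n^-,\qquad n\in\bN,
\end{equation}
where
\[
Q_n^+=\sum_{m=1}^{n-1}\alpha(m,n-m)f_mf_{n-m},\qquad
Q_n^-=2f_n\sum_{m=1}^\infty\alpha(n,m)f_m .
\]
Here $d(n)>0$ is the diffusion rate, and the symmetric function $\alpha\ge0$ is the coagulation propensity. We adopt the notion of weak solution used by Hammond and Rezakhanlou \cite{HR}. It requires that $Q_n^\pm\in L^1(\bR^N\times[0,T])$ for all $n$ and $T$, and that each equation hold in Duhamel form. We write $X_a=\sum_nn^af_n$.

\begin{definition}
The mass of a weak solution is $I(t)=\int X_1(x,t)\,dx$, a non-increasing function of $t$. The solution conserves mass if $I$ is constant. It gels by time $T$ if $I(T)<I(0)$.
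\end{definition}

For spatially homogeneous solutions, gelation requires superlinear propensities. Mass is conserved if $\alpha(n,m)\le C(n+m)$ \cite{BC}, and is lost for the standard propensities of homogeneity greater than one \cite{EMP}. Much of the work on \eqref{eq} has sought to extend the first statement to diffusing particles.

When $d$ is bounded away from zero and infinity, this programme has largely succeeded. Linear growth of $\alpha$ is treated in \cite{HR} for non-increasing $d$. On bounded domains, Ca\~nizo, Desvillettes and Fellner \cite{CDF} treat essentially all sublinear propensities without monotonicity of $d$; see also \cite{BDF}. Bouton \cite{Bo} has recently reached linear growth in that setting for $N\le2$.

Heavy particles diffuse slowly, however, and the physically natural case is $d(n)\to0$. The results for this case ask $\alpha$ to compensate for the decay of $d$ \cite{HR,CDF2,R1,R2,No}. The basic hypothesis is that of \cite{HR},
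\begin{equation}\label{HRcond}
\alpha(n,m)=o\big((n+m)(d(n)+d(m))\big).
\end{equation}
If $\alpha(n,m)\le C(n+m)^\gamma$ and $d(n)\asymp n^{-b}$, it holds when $\gamma+b<1$. Without such a link between $\alpha$ and $d$, mass conservation has been an open question even for bounded $\alpha$; the criterion of \cite{Wr} for that case needs further information on the solution. One might suspect that the link is only a feature of the proofs. We show that it is not: no power bound on $\alpha$ alone prevents gelation.

We write $x=(y,z)\in\bR\times\bR^{N-1}$ and $\bH=\{y>0\}$. When $N=1$, all conditions on $z$ are to be ignored. Our assumptions are as follows.

\medskip
{\bf Assumption 1.1} For some $b>0$, $d(n)=4^{-b\lfloor\log_4n\rfloor}$. Thus $d$ is non-increasing and $n^{-b}\le d(n)\le4^bn^{-b}$.

\medskip
{\bf Assumption 1.2} For some non-negative $\varphi\in C_c^\infty(\bH)$, $\varphi\not\equiv0$, the initial data are
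\[
f_1^0(y,z)=\varphi(y,z),\qquad f_2^0(y,z)=\varphi(-y,z),\qquad f_n^0=0\quad(n\ge3).
\]

{\bf Assumption 1.3} One of the following holds.
\begin{enumerate}
\item[(i)] $N=1$, $d$ is non-increasing, and $\alpha(n,m)\le C(n+m)(d(n)+d(m))^{1/2}$.
\item[(ii)] $\alpha$ is bounded and is non-decreasing in each variable.
\end{enumerate}

\begin{theorem}\label{th1} {\bf (Gelation)}
Let $N\ge1$ and $T\in(0,1]$, and suppose that Assumptions 1.1 and 1.2 hold. There are constants $P=P(b)$ and $C$, and symmetric propensities satisfying
\begin{equation}\label{bound}
0\le\alpha(n,m)\le C(n+m)^{1-b/2}\log^P(n+m),
\end{equation}
for which the following holds. Equation \eqref{eq} has exactly one weak solution. Each $f_n$ is smooth, and is bounded on bounded time intervals. The solution gels by time $T$, and $\int X_a(x,T)\,dx=\infty$ for every $a>1$.
\end{theorem}

The second theorem is elementary, and is included to delimit the first. Conditions of type (i) appear in \cite{R1,No}.

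\begin{theorem}\label{th2} {\bf (Conservation of mass)}
Suppose that Assumption 1.3 holds, that $X_1(\cdot,0)\in L^\infty(\bR^N)$ and that $X_2(\cdot,0)\in L^1(\bR^N)$. Then every weak solution conserves mass.
\end{theorem}

Under Assumption 1.1 we have $(n+m)^{1-b/2}\le(n+m)d(n)^{1/2}$. The two theorems therefore determine the threshold on the line.

\begin{corollary} {\bf (Critical exponent)}
Let $N=1$ and $\gamma\in\bR$, and let $d$ satisfy Assumption 1.1. Mass is conserved for all propensities $\alpha(n,m)=O((n+m)^\gamma)$ and all data as in Theorem \ref{th2} if and only if $\gamma\le1-b/2$.
\end{corollary}

\noindent{\bf Remark 1.1} For $b>2$ the propensities in Theorem \ref{th1} are bounded. For large $b$ they decay faster than any given power of $n+m$. For every $\gamma>0$, the theorem gives gelation with $\alpha=O((n+m)^\gamma)$ and some $b<2$.

\medskip
\noindent{\bf Remark 1.2} The loss of mass is caused by the decay of $d$. The propensities \eqref{bound} are sublinear, so they conserve mass in the homogeneous equation \cite{BC}, and also in \eqref{eq} when $d$ is constant \cite[Theorem 1.3]{HR}. Our example satisfies Assumption 1.2 of \cite{HR}, so that assumption does not yield finite moments without a hypothesis such as \eqref{HRcond}.

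\medskip
\noindent{\bf Remark 1.3} The propensities are designed for the purpose. They vanish for most pairs of masses, and the proof uses an exact mirror symmetry. Part (ii) of Assumption 1.3 shows that a bounded example can never be non-decreasing. We do not decide whether a sum such as $n^a+m^a$, $0<a<1$, can gel when $b$ is large. For $N\ge2$ we do not settle the range $1-b\le\gamma\le1-b/2$, which lies between \eqref{HRcond} and Theorem \ref{th1}.

\medskip
Several ingredients have antecedents. Thin reaction fronts between separated reactants were studied by G\'alfi and R\'acz \cite{GR}, and in the steady state by Ben-Naim and Redner \cite{BR}. Chains of mass doublings come from the theory of diagonal propensities \cite{BP}. Pierre and Schmitt \cite{PS} showed that unequal diffusion rates can cause blow-up in finite systems that dissipate mass. Designing a quadratic nonlinearity so that it rebuilds a configuration at ever smaller scales is in the spirit of Tao's work \cite{Tao} on an averaged Navier--Stokes equation.

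Section 2 describes the mechanism. Sections 3--5 prove Theorem \ref{th1}, and Section 6 proves Theorem \ref{th2}.

\section{The journey of a tracer particle}

As in \cite{HR}, it helps to follow a typical unit of mass. This section is heuristic and is not used in the proofs.

A particle of mass $n$ travels a distance $\ell=d(n)^{1/2}$ in unit time. Suppose that such particles carry unit mass per unit area of the hyperplane $\{y=0\}$, and lie within distance $\ell$ of it. Their density is then $1/(n\ell)$. If $\alpha\approx n^\gamma$, the tracer collides at rate $n^{\gamma-1+b/2}$. When $\gamma>1-b/2$, it can therefore double its mass infinitely often in finite time, provided that the slab keeps narrowing as $n$ grows. The difficulty is to make it narrow, since diffusion only spreads the particles out. We achieve this by repeating a cycle of four moves.

\medskip
{\em Compression.} Particles of mass $p$ are supplied on the right of the hyperplane, and particles of mass $p+1$ on the left. They have the same diffusion rate. Each kind reacts quickly with the other and not with itself. The tracer thus diffuses until it reaches the hyperplane, where it acquires mass $s=2p+1$.

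{\em Release.} Particles of mass $s$ react with each other at a moderate rate. Before its mass doubles, the tracer moves a controlled distance from the hyperplane. This distance is much smaller than the diffusion length of the next cycle. The step is governed by a scalar equation with a comparison principle, which preserves pointwise upper and lower bounds on the flux.

{\em Growth.} Further doublings follow, so quickly that the tracer hardly moves. Its mass becomes $2^rs$. Particles of this mass are far fewer than those of masses $p$ and $p+1$.

{\em Sorting.} The tracer absorbs one light particle, which has mass $p$ on the right and $p+1$ on the left. This creates two new masses, differing by one and separated by the hyperplane. They begin the next cycle. Sorting uses too few light particles to disturb the front.

\medskip
A particle that is not sorted promptly doubles once more and becomes inert. This gives upper bounds that hold everywhere, including where the cycle is not working, and it allows us to treat compactly supported data in any dimension. The duration of the $k$th cycle, and the fraction of the flux that it wastes, will both be summable in $k$.

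\section{Construction of the propensities}

Fix $b$, $\varphi$ and $T$. Choose $A>0$ with $3\varphi/A\le\min(y,1)$ on $\bH$, and let $K$ be the least integer with $Kb\ge3$. Let $k_0\ge4$ be a large integer, to be fixed in Section 5. For $k\ge1$, let $\eta_k$ be the largest power of $1/2$ that does not exceed $(k+k_0)^{-2}$. Then
\begin{equation}\label{eta}
\eta_k^2\le\eta_{k+1}\le\eta_k,\qquad \sum_k\eta_k\le1/k_0 .
\end{equation}
Define integers $r_k$, $s_k$, $p_k$ by
\[
2^{r_k+1}=\eta_k^{-2K},\qquad s_1=3,\qquad s_{k+1}=(2^{r_k+1}+1)s_k,\qquad p_k=(s_k-1)/2 .
\]
Thus $p_1=1$ and $p_{k+1}=2^{r_k}s_k+p_k$. The masses of {\em stage $k$} are
\[
p_k,\qquad p_k+1,\qquad 2^js_k\quad(0\le j\le r_k+1).
\]
No mass belongs to two stages, because $2^{r_k}s_k<p_{k+1}<p_{k+1}+1<2^{r_k+1}s_k<s_{k+1}$.

The number $\Pi_k=\prod_{j<k}\eta_j^{-2K}$ is a power of $4$, and $3\le s_k/\Pi_k\le3e^{1/k_0}<4$. Hence $p_k$, $p_k+1$ and $s_k$ all lie in $[\Pi_k,4\Pi_k)$. They have the common diffusion rate $\ell_k^2$, where $\ell_k=\Pi_k^{-b/2}$. Set
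\[
\vt_k=\ell_{k+1}/\ell_k=\eta_k^{Kb}\le\eta_k^3,\qquad L_k=\eta_k^3\vt_k,\qquad
\ve_k=2^{-r_k}\le\eta_k,\qquad \omega_k=s_k\ell_k/A .
\]
When we discuss a single stage, we omit the index $k$. The rates of a stage are
\begin{equation}\label{rates}
\mu=27L^{-27},\qquad\kappa=24L^{-3},\qquad\beta=5L^{-45},\qquad\lambda=L^{-25}.
\end{equation}
For each stage we define
\begin{equation}\label{kernel}
\begin{aligned}
\alpha(p,p+1)&=\omega\mu/2,&\qquad \alpha(2^js,2^js)&=2^{j-1}\omega\beta\quad(1\le j\le r),\\
\alpha(s,s)&=\omega\kappa/2,& \alpha(2^rs,p)=\alpha(2^rs,p+1)&=\omega\lambda/2 .
\end{aligned}
\end{equation}
We extend $\alpha$ by symmetry, and set it to zero on all other pairs. In particular, particles of mass $2^{r+1}s$ are inert.

\begin{lemma}\label{lembound}
These propensities satisfy \eqref{bound}, with $P$ depending only on $b$.
\end{lemma}

\pf{Proof} Each pair $(n,m)$ in \eqref{kernel} satisfies $s\le n+m\le\eta^{-2K}s$. Since $\ell\le2^bs^{-b/2}$,
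\[
\alpha(n,m)\le5\cdot2^r\omega L^{-45}\le Cs^{1-b/2}\eta^{-2K}L^{-45}\le C(n+m)^{1-b/2}\eta^{-P/2},
\]
where $P/2=2K+Kb+45(3+Kb)$. Finally $s_k\ge3^k$, so $\eta_k^{-1}\le2(k+k_0)^2\le C\log^2(n+m)$.\qed

\begin{lemma}\label{lemwp}
Under Assumption 1.2, equation \eqref{eq} has exactly one weak solution. Each $f_n$ is smooth, and is bounded in $L^1\cap L^\infty$ on bounded time intervals. It vanishes if $n$ belongs to no stage. The reflection $y\mapsto-y$ exchanges $f_{p_k}$ with $f_{p_k+1}$ for every $k$, and preserves the other densities.
\end{lemma}

\pf{Proof} The term $Q_n^+$ involves only masses smaller than $n$. Drop $Q_n^-$ from Duhamel's formula and argue by induction on $n$. This bounds every $f_n$ in $L^1\cap L^\infty$ on bounded time intervals, and shows that $f_n=0$ if $n$ belongs to no stage.

The densities of stage $k$ satisfy a finite semilinear system with polynomial nonlinearity. Its only input is a pair of source terms determined by stage $k-1$. We solve these systems in turn. Each has a unique bounded local solution, which is smooth and non-negative, and the bounds just described make it global. The equations and the data are invariant under the stated reflection and exchange, so uniqueness gives the symmetry.\qed

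We now rescale stage $k$. Put
\[
a^+(x,t)=\omega f_p(\ell x,t),\qquad a^-(x,t)=\omega f_{p+1}(\ell x,t),\qquad
c_j(x,t)=2^j\omega f_{2^js}(\ell x,t),
\]
and $D_j=d(2^js)/\ell^2\in(0,1]$. By \eqref{kernel},
\begin{equation}\label{sys}
\begin{aligned}
\heat a^\pm&=S^\pm-\mu a^+a^--\ve\lambda c_ra^\pm,\\
\heat c_0&=\mu a^+a^--\kappa c_0^2,\\
(\partial_t-D_1\Delta)c_1&=\kappa c_0^2-\beta c_1^2,\\
(\partial_t-D_j\Delta)c_j&=\beta c_{j-1}^2-\beta c_j^2\qquad(1<j<r),\\
(\partial_t-D_r\Delta)c_r&=\beta c_{r-1}^2-\beta c_r^2-\lambda c_r(a^++a^-).
\end{aligned}
\end{equation}
All of these functions vanish at $t=0$, except $a^\pm$ in stage $1$. In stage $1$ we have $S^\pm=0$. Since $\omega_{k+1}/\omega_k=(2^{r+1}+1)\vt$, the sources of the next stage are
\begin{equation}\label{next}
S^\pm_{k+1}(x,t)=(2+\ve)\,\vt\,\lambda\,(c_ra^\pm)(\vt x,t).
\end{equation}
The $c_j$ are even in $y$, and $u=a^+-a^-$ is odd. It satisfies
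\begin{equation}\label{ueq}
\heat u=S^+-S^--\ve q,\qquad\text{where } q=\lambda c_ru .
\end{equation}
Let $u^0$ solve $\heat u^0=S^+-S^-$ with the same initial value as $u$. It is odd in $y$, and is determined by the data and the earlier stages.

\section{Pointwise bounds for a single stage}

The normal derivative of $u^0$ on $\{y=0\}$ is the flux of mass offered to the front. The following property bounds it from above everywhere, and from below in a cylinder.

\begin{definition}
Stage $k$ has property $\mathcal P(\uJ,\oJ,R,\tau)$ if, on $\bH\times[0,T]$,
\begin{equation}\label{P1}
S^-\le\min(S^+,L^3),\qquad 0\le u^0\le\min(\oJ y,1),
\end{equation}
and if
\begin{equation}\label{P2}
u^0\ge\uJ y\qquad\text{for } 0\le y\le\eta^4,\quad|z|\le R,\quad\tau\le t\le T .
\end{equation}
\end{definition}

\begin{proposition}\label{prop}
There is a constant $C_*=C_*(N)$, and for each $\theta\in(0,1]$ a number $\eta_*=\eta_*(\theta,N,b)>0$, such that the following holds. Suppose that stage $k$ has property $\mathcal P(\uJ,\oJ,R,\tau)$, where $\theta\le\uJ\le\oJ\le2$, and that $\eta_k\le\eta_*$. Then stage $k+1$ has property
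\[
\mathcal P\big(\uJ-C_*\eta_k,\ \oJ+C_*\eta_k,\ (R-3)/\vt_k,\ \tau+3\eta_k^2\big).
\]
\end{proposition}

Throughout this section we assume the hypotheses of the proposition, and $C$ denotes constants that depend only on $N$. We take $\eta_*$ small enough for the inequalities below. In particular $r\le1/L$. Recall that $L\le\eta^6$ and $T\le1$.

We use the maximum principle in the following form. Let $v$ be bounded, with $\heat v\le0$ wherever $v>0$. Suppose that $\partial_yv\ge0$ on $\{y=0\}$, and that $v\le0$ on the rest of the parabolic boundary of the region considered. Then $v\le0$.

For $0<J\le2$, define
\[
\Phi_J(y)=\frac{L^3}{4(|y|+LJ^{-1/3})^2},\qquad
\sigma_J(y)=\kappa\Phi_J(y)^2=\frac{3L^3}{2(|y|+LJ^{-1/3})^4}.
\]
This is the steady state of the release step when the flux is $J$. Indeed, $\Phi_J''=\kappa\Phi_J^2$ for $y>0$, and $\Phi_J'(0+)=-J/2$. Direct calculation gives
\begin{equation}\label{prof1}
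\Phi_J\le L,\qquad\int_\bR\Phi_J\,dy\le L^2,\qquad\sigma_J\le\frac4L,\qquad|\sigma_J'|\le\frac{20}{L^2},
\end{equation}
\begin{equation}\label{prof2}
\int_0^\infty\sigma_J\,dy=\frac J2,\qquad\int_0^\infty y\sigma_J\,dy\le L,\qquad
\int_{\eta L}^{L/\eta}\sigma_J\,dy\ge\frac J2-5\eta .
\end{equation}

Put $F(z,t)=\partial_yu(0,z,t)$. By the mirror symmetry,
\begin{equation}\label{bc}
\partial_ya^-=-F/2,\qquad\partial_yc_0=0\qquad\text{on }\{y=0\}.
\end{equation}
The sum $w=c_0+a^-$ vanishes initially on $\bH$, and satisfies
\begin{equation}\label{weq}
\heat w=S^--\kappa c_0^2-\ve\lambda c_ra^-,\qquad\partial_yw|_{y=0}=-F/2 .
\end{equation}

\begin{lemma}\label{lemup}
On $\bH\times[0,T]$ we have $0\le u\le u^0$ and
\[
a^-\le L^9,\qquad\kappa c_0^2\le\sigma_{\oJ}+CL,\qquad c_j\le L^{22}\quad(1\le j\le r).
\]
Consequently $0\le F\le\oJ$, $\ 0\le q\le L^{-3}$ and $\lambda c_ra^-\le L^6$ there.
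\end{lemma}

\pf{Proof} Equation \eqref{ueq} is linear in $u$, with a non-negative absorption coefficient. On $\bH$ its source and initial value are non-negative, and $u=0$ on $\{y=0\}$. Hence $0\le u\le u^0$, and so $0\le F\le\oJ\le2$.

Since $a^+\ge a^-$ and $S^-\le1$ on $\bH$, we have $\heat a^-\le1-\mu(a^-)^2$ there. The function
\[
\bar a=\frac{6}{\mu(y+h)^2}+\mu^{-1/2},\qquad h=(12/\mu)^{1/3},
\]
satisfies $-\bar a''+\mu\bar a^2\ge1$ and $\bar a'(0)=-1\le-F/2$. By \eqref{bc} and the maximum principle, $a^-\le\bar a\le3\mu^{-1/3}=L^9$.

Next let $v=w-\Phi_{\oJ}-L^9-L^3t$. Wherever $v>0$ we have $c_0>\Phi_{\oJ}$, so \eqref{weq} gives
\[
\heat v\le S^--L^3-\kappa c_0^2+\kappa\Phi_{\oJ}^2\le0 .
\]
On $\{y=0\}$ we have $\partial_yv=(\oJ-F)/2\ge0$. Thus $v\le0$, and $c_0\le\Phi_{\oJ}+2L^3$. By \eqref{prof1},
\[
\kappa c_0^2\le\sigma_{\oJ}+CL\le5/L .
\]
By evenness this holds on all of $\bR^N$. Since $\beta(L^{22})^2=5/L$, comparison with a constant in \eqref{sys} gives $c_j\le L^{22}$ for $j=1,\dots,r$ in turn. Hence $\lambda c_r\le L^{-3}$, and the remaining claims follow from $u\le1$ and $a^-\le L^9$.\qed

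Adding the equations for $c_1,\dots,c_r$, we obtain
\begin{equation}\label{balance}
\lambda c_r(a^++a^-)+\beta c_r^2=\kappa c_0^2-E,\qquad E=\sum_{j=1}^r(\partial_t-D_j\Delta)c_j .
\end{equation}
The term $E$ is small after a slight smoothing. This expresses the fact that growth and sorting take place almost on the spot.

Let $\rho=L^{10}$. Choose a smooth probability density $\zeta(x,t)$ supported in $\{|x|\le\rho,\ 0\le t\le\rho\}$, even in $y$ and non-increasing in $|y|$, with $\|\partial_t\zeta\|_{L^1}+\|\Delta\zeta\|_{L^1}\le C\rho^{-2}$. Extend $q$ and the $c_j$ by zero to $t<0$. Because the $c_j$ vanish at $t=0$, Lemma \ref{lemup} and \eqref{prof1} give
\begin{equation}\label{small}
|E*\zeta|\le CrL^{22}\rho^{-2}\le CL,\qquad|\sigma_J*\zeta-\sigma_J|\le CL .
\end{equation}

For $0<D\le1$, let $U_D$ solve $(\partial_t-D\Delta)U_D=q$ on $\bR^N$, with $U_D=0$ for $t\le0$. It is odd in $y$. By \eqref{next} and \eqref{ueq},
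\begin{equation}\label{twouses}
u^0-u=\ve U_1,\qquad u^0_{k+1}(x,t)=(2+\ve)\,\vt\,U_{\vt^2}(\vt x,t).
\end{equation}
Thus one family of functions controls both the depletion of the present stage and the supply to the next.

\begin{lemma}\label{lemU}
On $\bH\times[0,T]$ we have $q*\zeta\ge0$ and
\begin{equation}\label{moll}
D\,|U_D-U_D*\zeta|\le CL^2\min(y,1),
\end{equation}
\begin{equation}\label{Uup}
0\le DU_D\le\min\big\{(\oJ/2+CL)\,y,\ CL\big\}.
\end{equation}
\end{lemma}

\pf{Proof} The function $q$ is odd in $y$ and non-negative on $\bH$. Hence $U_D\ge0$ on $\bH$. The symmetry and monotonicity of $\zeta$ give $q*\zeta\ge0$ on $\bH$ as well.

Let $\Gamma_t$ be the heat kernel on $\bR^N$, extended by zero to $t\le0$. Take $|\xi|\le\rho$, $0\le t'\le\rho$ and $i\in\{0,1\}$. Treating $t\le2\rho$ and $t>2\rho$ separately, we find
\begin{align*}
\int_0^1&\big\|\nabla^i\Gamma_{Dt}-\nabla^i\Gamma_{D(t-t')}(\cdot-\xi)\big\|_{L^1}\,dt\\
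&\le C\int_0^{2\rho}(Dt)^{-i/2}dt+C\rho\int_\rho^1\Big[(Dt)^{-(i+1)/2}+t^{-1}(Dt)^{-i/2}\Big]dt
\le\frac{C\rho^{1/2}}D .
\end{align*}
Since $|q|\le L^{-3}$ and $\rho^{1/2}=L^5$, both $U_D-U_D*\zeta$ and its gradient are bounded by $CL^2/D$. This difference is odd in $y$, which proves \eqref{moll}.

By \eqref{balance}, $|q|\le\kappa c_0^2-E$. Lemma \ref{lemup} and \eqref{small} then give $q*\zeta\le\sigma_{\oJ}+CL$. The function $U_D*\zeta$ solves the Dirichlet problem on $\bH$ with source $q*\zeta$ and zero initial value. For $t\le1$, the solution of that problem with source $1$ is at most $\min(1,CyD^{-1/2})$. Hence
\[
D\,U_D*\zeta\le\int_0^\infty\min(y,y')\,\sigma_{\oJ}(y')\,dy'+CL\min(y,1).
\]
Now \eqref{Uup} follows from \eqref{prof2} and \eqref{moll}.\qed

We turn to lower bounds. Put $J'=\uJ-2\eta$, so that $J'\ge\theta/2$.

\begin{lemma}\label{lemlow}
We have
\begin{align}
u&\ge J'y&&\text{for } 0\le y\le\eta^4,\ \ |z|\le R,\ \ \tau\le t\le T,\label{ulow}\\
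\kappa c_0^2&\ge\sigma_{J'}-C\eta^2/L&&\text{for } y\ge0,\ \ |z|\le R-1,\ \ \tau+\eta^2\le t\le T.\label{clow}
\end{align}
\end{lemma}

\pf{Proof} By \eqref{twouses} and \eqref{Uup}, $u^0-u\le2\ve y\le2\eta y$ on $\bH$. With \eqref{P2} this gives \eqref{ulow}. In particular $F\ge J'$ for $|z|\le R$ and $t\ge\tau$.

Fix $z_0$ and $t_0$ with $|z_0|\le R-1$ and $\tau+\eta^2\le t_0\le T$. We work in the region
\[
y>0,\qquad|z-z_0|<1,\qquad0<t':=t-t_0+\eta^2\le\eta^2 .
\]
Let $v=\Phi_{J'}-w$. Then $v\le\Phi_{J'}\le L$, and $\partial_yv=(F-J')/2\ge0$ on $\{y=0\}$. Wherever $v>0$ we have $c_0<\Phi_{J'}$, so \eqref{weq} and Lemma \ref{lemup} give $\heat v\le L^6$.

Let $\Psi(y,t')$ solve the one-dimensional heat equation on $\bR$ with initial value $\Phi_{J'}$. The function
\[
B=\Psi(y,t')+L\big(|z-z_0|^2+2Nt'\big)+L^6t'
\]
satisfies $\heat B\ge L^6$, and $\partial_yB=0$ on $\{y=0\}$. It dominates $v$ when $t'=0$ and when $|z-z_0|=1$. Hence $v\le B$.

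By \eqref{prof1}, $\Psi(y,\eta^2)\le L^2/\eta\le\eta^2L$. So $v(y,z_0,t_0)\le C\eta^2L$. Since $c_0\ge w-L^9$, it follows that $c_0\ge\Phi_{J'}-C\eta^2L$ at $(y,z_0,t_0)$. As $c_0\ge0$ and $\Phi_{J'}\le L$, this yields $c_0^2\ge\Phi_{J'}^2-C\eta^2L^2$, which is \eqref{clow}.\qed

The next lemma shows that nearly all of the flux is sorted, and that it reaches the next front.

\begin{lemma}\label{lemsort}
Let $D=\vt^2$. Then
\[
DU_D\ge(\uJ/2-C\eta)\,y\qquad\text{for } 0\le y\le\eta L,\quad|z|\le R-3,\quad\tau+3\eta^2\le t\le T .
\]
\end{lemma}

\pf{Proof} {\bf Step 1.} Consider the set where $\eta L/2\le y\le2L/\eta$, $|z|\le R$ and $t\ge\tau$. Since $2L/\eta\le\eta^4$, inequality \eqref{ulow} gives $u\ge\theta\eta L/4$ on this set. By \eqref{rates} and Lemma \ref{lemup},
\[
\beta c_r^2\le5L^{-23}c_r=\frac{5L^2}{u}\,q\le\frac{20L}{\theta\eta}\,q\le\eta q .
\]
Also $\lambda c_r(a^++a^-)=q+2\lambda c_ra^-\le q+2L^6$. Thus \eqref{balance} gives
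\[
(1+\eta)q\ge\kappa c_0^2-E-2L^6
\]
on the set. We convolve with $\zeta$, and use \eqref{small}, \eqref{clow} and $q*\zeta\ge0$. The result is
\begin{equation}\label{qlow}
(1+\eta)\,q*\zeta\ge\big(\sigma_{J'}-C\eta^2/L\big)_+
\end{equation}
for $\eta L\le y\le L/\eta$, $|z|\le R-2$ and $\tau+2\eta^2\le t\le T$.

\medskip
\noindent{\bf Step 2.} The Dirichlet kernel of $\partial_t-D\Delta$ on $\bH$ is the product of the free kernel in $z$ and
\[
G(y,y',t)=(4\pi Dt)^{-1/2}\Big(e^{-(y-y')^2/4Dt}-e^{-(y+y')^2/4Dt}\Big).
\]
We have $\int_0^\infty G\,dt=\min(y,y')/D$ and $G\le yy'/(2\sqrt\pi(Dt)^{3/2})$. So, for $y\le y'\le L/\eta$,
\[
\int_0^{\eta^2}G(y,y',t)\,dt\ge\frac yD\Big(1-\frac{y'}{\eta\vt}\Big)\ge\frac yD(1-\eta),
\]
because $L=\eta^3\vt$. At times $t\le\eta^2$, the free kernel in $z$ gives mass at least $1-2N\eta^2$ to the unit ball.

Let $(y,z,t)$ be as in the lemma, and write Duhamel's formula for $U_D*\zeta$ on $\bH$. Its integrand is non-negative. We keep only the contributions with $\eta L\le y'\le L/\eta$, $|z'-z|\le1$ and elapsed time at most $\eta^2$. Inequality \eqref{qlow} applies to all of them, so by \eqref{prof2},
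\[
D\,U_D*\zeta\ge(1-C\eta)\,y\int_{\eta L}^{L/\eta}\big(\sigma_{J'}-C\eta^2/L\big)_+\,dy'\ge(\uJ/2-C\eta)\,y .
\]
The lemma now follows from \eqref{moll}.\qed

\pf{Proof of Proposition \ref{prop}} By \eqref{next}, $S^+_{k+1}-S^-_{k+1}$ is a positive multiple of $q(\vt x,t)$, so it is non-negative on $\bH$. By Lemma \ref{lemup} and \eqref{eta},
\[
S^-_{k+1}\le3\vt L_k^6\le L_k^6\le L_{k+1}^3\qquad\text{on }\bH .
\]
By \eqref{twouses} and \eqref{Uup}, on $\bH$ we have
\[
0\le u^0_{k+1}\le(2+\ve)(\oJ/2+CL)\,y\le(\oJ+C\eta)\,y,\qquad u^0_{k+1}\le CL/\vt=C\eta^3\le1 .
\]
This is \eqref{P1} for stage $k+1$. Finally, \eqref{twouses} and Lemma \ref{lemsort} give $u^0_{k+1}\ge(\uJ-C\eta)y$ for
\[
0\le y\le\eta L/\vt=\eta_k^4,\qquad|z|\le(R-3)/\vt,\qquad\tau+3\eta^2\le t\le T .
\]
Since $\eta_{k+1}\le\eta_k$, this implies \eqref{P2} for stage $k+1$.\qed

\section{Gelation}

\pf{Proof of Theorem \ref{th1}} In view of Lemmas \ref{lembound} and \ref{lemwp}, it remains to choose $k_0$ and to prove the two assertions about time $T$.

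\medskip
\noindent{\bf Step 1.} In stage $1$ we have $\ell_1=1$, $\omega_1=3/A$ and $S^\pm=0$. On $\bH$, the function $u^0$ solves the Dirichlet heat equation with initial value $3\varphi/A$. It does not depend on $k_0$, and $0\le u^0\le\min(y,1)$ by the choice of $A$. The formula for the Dirichlet kernel shows that there is $\theta\in(0,1/2]$ with
\[
u^0\ge2\theta y\qquad\text{for } 0\le y\le1,\quad|z|\le7,\quad T/2\le t\le T .
\]
So stage $1$ has property $\mathcal P(2\theta,1,7,T/2)$, whatever the value of $k_0$. We now fix $k_0$ so large that
\[
\eta_1\le\eta_*(\theta,N,b),\qquad C_*/k_0\le\theta,\qquad3/k_0\le T/4 .
\]
By \eqref{eta}, Proposition \ref{prop} can be applied to every stage in turn. Stage $k$ has property $\mathcal P(\uJ_k,\oJ_k,R_k,\tau_k)$, with
\begin{equation}\label{all}
\theta\le\uJ_k\le\oJ_k\le2,\qquad\tau_k\le\frac{3T}4,\qquad\ell_kR_k=7-3\sum_{j<k}\ell_j\ge1 .
\end{equation}
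For the last inequality we used $\ell_j\le2^{1-j}$.

\medskip
\noindent{\bf Step 2.} Let $V$ be the volume of the unit ball of $\bR^{N-1}$, with $V=1$ when $N=1$. For $k\ge2$, the function $u^0$ vanishes initially and has the non-negative source $S^+-S^-$ on $\bH$. Its total flux through $\{y=0\}$ therefore cannot exceed its total source. By \eqref{P2} and \eqref{all},
\[
\int_0^T\!\!\int_\bH S^+\,dx\,dt\ge\int_0^T\!\!\int\partial_yu^0(0,z,t)\,dz\,dt\ge\theta V\ell_k^{1-N}\,\frac T4 .
\]
In the original variables, the number of particles of mass $p_k$ created by time $T$ is
\[
\int_0^T\!\!\int Q^+_{p_k}\,dx\,dt=\frac{\ell_k^N}{\omega_k}\int_0^T\!\!\int S^+\,dx\,dt\ge\frac{A\theta VT}{4s_k}.
\]
By symmetry, equally many particles of mass $p_k+1$ are created. Together they carry mass at least $\delta:=A\theta VT/4$.

Let $\Sigma_k$ be the finite set of masses belonging to stages $1,\dots,k-1$. Reactions among these masses preserve $\sum_{n\in\Sigma_k}nf_n$, except for the two that create $p_k$ and $p_k+1$. No other reaction involves a mass in $\Sigma_k$. Integrating \eqref{eq}, we obtain
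\[
\sum_{n\in\Sigma_k}n\int f_n(x,T)\,dx\le I(0)-\delta\qquad(k\ge2).
\]
The sets $\Sigma_k$ increase, and their union contains every $n$ with $f_n\not\equiv0$. Letting $k\to\infty$ gives $I(T)\le I(0)-\delta$.

\medskip
\noindent{\bf Final Step.} On $\bH$ we have $a^+\ge u$. Hence \eqref{ulow} and \eqref{all} give
\[
\int f_{p_k}(x,T)\,dx=\frac{\ell_k^N}{\omega_k}\int a^+(x,T)\,dx\ge\frac{A\theta V\eta_k^8}{4s_k}.
\]
Now $p_k\ge s_k/3\ge3^{k-1}$, while $\eta_k$ decays only polynomially in $k$. For $a>1$, it follows that $p_k^a\int f_{p_k}(x,T)\,dx\to\infty$. Thus $\int X_a(x,T)\,dx=\infty$.\qed

\section{Mass conservation}

\pf{Proof of Theorem \ref{th2}} Put $H=\|X_1(\cdot,0)\|_{L^\infty}$. We first show that, under either part of Assumption 1.3, there is a constant $C$ with
\begin{equation}\label{key}
\sum_{m\le n}m\,\alpha(n,m)f_m\le Cn\qquad\text{a.e., for every } n .
\end{equation}

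Suppose that (i) holds. Lemma 4.1 of \cite{HR} states that, for non-increasing $d$, the sum $\sum_mm\,d(m)^{N/2}f_m$ is at most $d(1)^{N/2}$ times the solution of the heat equation with diffusion rate $d(1)$ and initial value $X_1(\cdot,0)$. Hence $\sum_mm\,d(m)^{1/2}f_m\le d(1)^{1/2}H$. Since $\alpha(n,m)\le Cn\,d(m)^{1/2}$ for $m\le n$, this gives \eqref{key}.

Suppose instead that (ii) holds. We show by induction that $nf_n\le H$; monotonicity of $\alpha$ is used in a similar way in \cite{LM}. Write $Q_n^-=\Lambda_nf_n$. If the bound holds for all masses smaller than $n$, then the symmetry and monotonicity of $\alpha$ give
\[
nQ_n^+=2\sum_{m<n}\alpha(n-m,m)\,(n-m)f_{n-m}\,f_m\le2H\sum_{m<n}\alpha(n,m)f_m\le H\Lambda_n .
\]
Thus $Q_n^+-Q_n^-\le0$ wherever $nf_n>H$. By Kato's inequality, $\int(nf_n-H)_+\,dx$ is non-increasing, and so it is zero. As $\alpha$ is bounded, \eqref{key} follows.

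For finitely supported $\phi$ we have the identity
\[
\frac d{dt}\int\sum_n\phi(n)f_n\,dx=\int\sum_{n,m}\alpha(n,m)\big(\phi(n+m)-\phi(n)-\phi(m)\big)f_nf_m\,dx .
\]
Take $\phi(n)=n^2\mathbf 1_{n\le M}$. By \eqref{key},
\[
\frac d{dt}\int\sum_{n\le M}n^2f_n\,dx\le4\int\sum_{n\le M}nf_n\sum_{m\le n}m\,\alpha(n,m)f_m\,dx\le4C\int\sum_{n\le M}n^2f_n\,dx .
\]
Gronwall's inequality shows that $\int X_2\,dx$ is bounded on bounded time intervals. By \eqref{key} again, $\sum_{n,m}nm\,\alpha(n,m)f_nf_m\le2CX_2$ is integrable on $\bR^N\times[0,t]$. Finally, the choice $\phi(n)=n\mathbf 1_{n\le M}$ gives
\[
\int\sum_{n\le M}n\big(f_n(x,0)-f_n(x,t)\big)dx=2\int_0^t\!\!\int\sum_{n\le M<n+m}n\,\alpha(n,m)f_nf_m\,dx\,dt' .
\]
The right-hand side tends to zero as $M\to\infty$, by dominated convergence. Hence $I(t)=I(0)$.\qed

\end{document}
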